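\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
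\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introbost}{Theorem~\ref{bost}}

\begin{document}

\title[Baum-Connes for hierarchically hyperbolic groups]
{The Baum-Connes conjecture for mapping class groups and hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every subgroup of a hierarchically hyperbolic group satisfies the Baum-Connes conjecture, and the Bost conjecture with coefficients. This applies to the mapping class groups of all orientable surfaces of finite type.
\end{abstract}
\maketitle

\section{Introduction.}

For a countable group $\G$, the Baum-Connes conjecture predicts that the assembly map $K_*^{\rm top}(\G)\to K_*(C^*_r(\G))$ is bijective~\cite{BCH}. Injectivity gives the Novikov conjecture for $\G$. When $\G$ is torsion free, surjectivity gives the Kadison-Kaplansky conjecture. Counterexamples among finitely generated groups have recently been announced~\cite{OAI}.

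Higson and Kasparov~\cite{HK} established the conjecture for a-T-menable groups. Lafforgue~\cite{L1} established it for groups with property RD that act properly on suitable strongly bolic spaces. In~\cite{MY}, Mineyev and Yu construct a strongly bolic metric on each hyperbolic group, and so obtain the conjecture for all subgroups of hyperbolic groups. Lafforgue proved this independently, and later allowed arbitrary coefficients~\cite{L3}. Large classes of relatively hyperbolic groups have been treated by Lajoinie-Dodel~\cite{LD} and by Nishikawa and Petrosyan~\cite{NP}.

For mapping class groups, injectivity follows from work of Hamenst\"adt~\cite{Ha} and Kida~\cite{Ki}, and property RD is due to Behrstock and Minsky~\cite{BM}. Surjectivity has remained open, even for the closed surface of genus two~\cite{NP}. The method of~\cite{MY} meets an obstruction here: in genus at least three, the mapping class group has no proper action by semisimple isometries on a strongly bolic space~\cite{HHP2}.

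In this paper we extend the theorem of Mineyev and Yu from hyperbolic groups to the hierarchically hyperbolic groups of Behrstock, Hagen and Sisto: \emph{every subgroup of a hierarchically hyperbolic group satisfies the Baum-Connes conjecture} (Theorem~\ref{bc}). This class contains the hyperbolic groups and the mapping class groups. It is closed under direct products, and it contains every group hyperbolic relative to groups in the class~\cite{BHS}. We do not obtain the Baum-Connes conjecture with coefficients.

Property RD is known for these groups, and it reduces Theorem~\ref{bc} to the following strong form of the Bost conjecture.

\begin{introbost}
Let $\G$ be a countable group with a finite subnormal series in which each quotient is amenable or embeds in a hierarchically hyperbolic group. Then the assembly map
$$\mu_{\cA}:K_*^{\rm top}(\G,A)\to K_*(\cA(\G,A))$$
is bijective for every unconditional completion $\cA(\G)$ and every separable $\G$-$C^*$-algebra $A$.
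\end{introbost}

We start from the exponentially weighted $\ell^1$ chain complex used by Lafforgue~\cite{L1}. He deforms it to the $\gamma$ element, and that deformation is where strong bolicity is needed. We use the complex instead as a transfer to a Higson compactification. We then show that the action on the boundary is amenable relative to simpler subgroups, and argue by induction. The scheme of transfer, relative amenability and induction comes from work on the Farrell-Jones conjecture, in particular its proof for mapping class groups by Bartels and Bestvina~\cite{BB}; see also~\cite{DMS}. The idea of extending an index one cycle over a compactification goes back to Kasparov~\cite{K1}.

Section~2 collects the geometric background. Section~3 sets up the K-theory and deals with relatively amenable actions. Section~4 constructs the transfer. Section~5 builds the measures that give relative amenability, and Section~6 describes the subgroups left over. Section~7 carries out the induction and deduces the main results.

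\section{Hierarchically hyperbolic groups and bicombings.}

This section fixes notation and states the geometric results that we quote.

\subsection{Hierarchically hyperbolic groups.}
We refer to~\cite{BHS} for the axioms. A hierarchically hyperbolic structure on a quasigeodesic space $Y$ has a set $\fS$ of {\sf domains}. Each domain $U$ comes with a uniformly hyperbolic geodesic space $\cC U$ and a coarse projection $\pi_U:Y\to\cC U$. Two domains are {\sf nested} ($U\nest W$, or $U\pnest W$ if also $U\ne W$), {\sf orthogonal} ($U\perp W$), or {\sf transverse} ($U\trans W$). Nesting is a partial order with a greatest element. The maximal length of a chain is finite and is called the {\sf complexity}. If $U\pnest W$ or $U\trans W$, there is a uniformly bounded set $\rho^U_W\subseteq\cC W$.

An {\sf automorphism} $g$ consists of an isometry of $Y$, a permutation of $\fS$ preserving the three relations, and isometries $\cC U\to\cC(gU)$ that commute with the $\pi$'s and the $\rho$'s. We call $U$ {\sf bounded} or {\sf unbounded} according as $\cC U$ is.

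\begin{definition}
An {\sf HH graph} is the vertex set $Y$ of a connected locally finite graph, together with a hierarchically hyperbolic structure such that
\begin{itemize}
\item[(1)] the projections are uniformly coarsely onto;
\item[(2)] the spaces $\cC U$ with $U$ bounded have uniformly bounded diameter;
\item[(3)] the automorphism group has finitely many orbits in $Y$.
\end{itemize}
\end{definition}

A finitely generated group is {\sf hierarchically hyperbolic} if its Cayley graph has a hierarchically hyperbolic structure on which left multiplication acts by automorphisms, with finitely many orbits of domains. Exact equivariance and condition~(1) are standard normalizations~\cite{DHS}. The Cayley graph is then an HH graph.

Let $Y$ be an HH graph. Put $d_U(x,y):=\diam(\pi_U(x)\cup\pi_U(y))$, and let $[x,y]_U$ denote a geodesic from $\pi_U(x)$ to $\pi_U(y)$. We write $\approx$ for ``at uniformly bounded distance''. Put
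$$I_\theta(x,y):=\{p\in Y\mid d_U(x,p)+d_U(p,y)\le d_U(x,y)+\theta\ \text{ for all }U\}.$$
Up to a change of $\theta$, this is the set of $p$ such that every $\pi_U(p)$ is $\theta$-close to $[x,y]_U$. Put $\fS_V:=\{T\mid T\nest V\}$. A {\sf family} is a set $\cU$ of pairwise orthogonal unbounded domains, and $\cU^\perp$ is the set of domains orthogonal to all its members.

For a large constant $\kappa$, put $\Rel(x,y):=\{U\mid d_U(x,y)\ge\kappa\}$. The following facts hold.
\begin{itemize}
\item[(H1)] $d_U(x,y)\le\kappa\, d(x,y)+\kappa$. If $U\nest V$ and $V\perp W$, then $U\perp W$. Families have bounded cardinality. If $U\nest W$ or $U\perp W$, then $\rho^U_T\approx\rho^W_T$ whenever both sets are defined.
\item[(H2)] If $U\trans W$ and $x\in Y$, then $\pi_W(x)\approx\rho^U_W$ or $\pi_U(x)\approx\rho^W_U$.
\item[(H3)] If $U\pnest W$ and $U\in\Rel(x,y)$, then $[x,y]_W$ passes within $\kappa$ of $\rho^U_W$.
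\item[(H4)] (Distance formula.) For $K\ge\kappa$, the sum of those $d_U(x,y)$ that are at least $K$ equals $d(x,y)$, up to multiplicative and additive constants depending on $K$. There is also a constant $\theta_0$ such that any $x,y$ are joined by a sequence of points of $I_{\theta_0}(x,y)$ with uniformly bounded steps.
\item[(H5)] (Large links.) Given $W,x,y$, there are at most $\kappa\, d_W(x,y)+\kappa$ domains $T_i\pnest W$ such that each $T\in\Rel(x,y)$ with $T\pnest W$ is nested in some $T_i$. (Passing up.) For every $K$ there is $k$ such that, among any $k$ elements of $\Rel(x,y)$, one is properly nested in a domain $T$ with $d_T(x,y)\ge K$.
\item[(H6)] (Product regions.) Let $\cU$ be a family. Given points $u_U\in\cC U$ for $U\in\cU$, there is $a\in Y$ with $\pi_U(a)\approx u_U$ for all $U\in\cU$. Given $a,x\in Y$, there is a point $a*x\in Y$ with
$$\pi_T(a*x)\approx\begin{cases}\pi_T(a)&\text{if $T$ is nested in a member of $\cU$,}\\ \pi_T(x)&\text{if }T\in\cU^\perp,\\ \rho^U_T&\text{if $U\in\cU$, and $U\pnest T$ or $U\trans T$.}\end{cases}$$
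For $\cU=\{V\}$ and $o\in Y$, the subspace ${\bf F}_V:=\{a*o\mid a\in Y\}$ is hierarchically hyperbolic with set of domains $\fS_V$.
\item[(H7)] For each $\theta$, the cardinality of $I_\theta(x,y)$ is bounded by a polynomial in $d(x,y)$.
\end{itemize}
For (H1)--(H6) see~\cite[Sections 1--5]{BHS} and~\cite[Lemma 1.5]{DHS}. The point $a*x$ for a family is obtained by iterating the construction for one domain. For (H7), the space $Y$ is coarse median of finite rank~\cite[Theorem 7.3]{BHS}, and a point $p\in I_\theta(x,y)$ is close to the median of $x,p,y$. Intervals in such a space have polynomial size~\cite[Section 9]{Bo}; see also~\cite{NWZ}.

We record three consequences. By (H4), each $\Rel(x,y)$ is finite, so there are only countably many unbounded domains. Next put $\la(x,y):=\sup_U d_U(x,y)$. Applying large links repeatedly, starting from the greatest domain, and then using (H4), we find $C$ with
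\begin{equation}\label{poly}
\#\Rel(x,y)+d(x,y)\le C\,(1+\la(x,y))^C.
\end{equation}
Finally, fix $o\in Y$ and an unbounded domain $W$. By (H6) and (H1), the distance from $\pi_T(o)$ to $\rho^W_T$ is bounded independently of $T$. Hence, with $g$ ranging over automorphisms,
\begin{equation}\label{fix}
\sup\{d_T(o,go)\mid gW=W,\ \text{ and $W\pnest T$ or $W\trans T$}\}<\infty.
\end{equation}

\subsection{Bicombings.}
A {\sf conical bicombing} on a metric space $X$ assigns to each pair $x,y$ a constant speed geodesic $c_{xy}:[0,1]\to X$ from $x$ to $y$, so that
$$d(c_{xy}(s),c_{x'y'}(s))\le(1-s)\,d(x,x')+s\,d(y,y').$$
A {\sf bicombed pair} $(X,Y)$ is such a space with a uniformly locally finite subset $Y$ that is $R_0$-dense for some $R_0$. Actions on bicombed pairs are required to be isometric and to preserve $Y$ and $c$.

\begin{proposition}[\cite{HHP,La}]\label{hull}
An HH graph $Y$ has a metric, quasiisometric to the graph metric, for which it is part of a bicombed pair $(X,Y)$ acted on by the automorphism group of $Y$.
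\end{proposition}

Indeed, \cite[Theorem A]{HHP} gives an invariant coarsely injective metric. Then $Y$ is coarsely dense in its injective hull $X$, and $X$ has an equivariant conical bicombing by~\cite[Proposition 3.8]{La}.

Let $c^r_x(y)$ be the point of $c_{xy}$ at distance $\min\{r,d(x,y)\}$ from $x$. Then
\begin{equation}\label{cone}
d\big(c^r_x(y),c^r_{x'}(y')\big)\le d(x,x')+2\min\Big\{1,\frac r{d(x,y)}\Big\}\,d(y,y').
\end{equation}
To see this, let $s$ be the smaller of the parameters of the two points. Apply the conical inequality at $s$. The remaining distance along the shorter geodesic is at most $s\,|d(x,y)-d(x',y')|$.

\section{Definition and properties of good subgroups.}

In this section we express the Bost conjecture as a vanishing property, and give two ways to establish that property.

A $\La$-algebra means a separable $C^*$-algebra with an action of a countable group $\La$. Tensor products are maximal. A $\La$-space is locally compact, Hausdorff and second countable.

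An {\sf unconditional completion} $\cA(\La)$ is a Banach algebra completion of $\mathbb C\La$ in which $|f|\le|f'|$ implies $\|f\|\le\|f'\|$. It restricts to an unconditional completion for each subgroup. For a $\La$-algebra $B$, the Banach algebra $\cA(\La,B)$ is the completion of the algebraic crossed product in the norm $\|\sum b_gu_g\|:=\big\|\sum\|b_g\|u_g\big\|_{\cA}$; see~\cite{L1,L2}.

We use Morita invariance in the following form~\cite{L1,Pa}: if $e$ is an idempotent multiplier of a Banach algebra $J$ and $JeJ$ spans a dense subspace, then $eJe\to J$ is an isomorphism on K-theory.

\begin{lemma}\label{functor}
The functor $B\mapsto K_*(\cA(\La,B))$ has the following properties.
\begin{itemize}
\item[(1)] It is homotopy invariant and stable, has six-term exact sequences, and commutes with increasing unions of invariant ideals. In particular it factors through $KK^\La$ and through $E^\La$.
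\item[(2)] Its value on an algebra induced from a $\La'$-algebra $B'$, where $\La'\le\La$, is $K_*(\cA(\La',B'))$.
\end{itemize}
\end{lemma}

\begin{proof}
A homotopy of equivariant homomorphisms induces a homotopy of Banach algebra homomorphisms. An element of $B/I$ lifts to an element of $B$ of the same norm, so $\cA(\La,B)/\cA(\La,I)=\cA(\La,B/I)$. K-theory commutes with inductive limits. Stability and (2) are cases of Morita invariance; in (2) take for $e$ the characteristic function of the base point of $\La/\La'$. The factorizations are the universal properties of the two theories~\cite{Th,GHT}.
\end{proof}

Fix a countable group $\G$, an unconditional completion $\cA(\G)$, and a $\G$-algebra $N$ that is {\sf weakly contractible}, that is, $KK^\La$-equivalent to $0$ for every finite $\La\le\G$. Our aim is to show that $K_*(\cA(\G,N))=0$. For $\La\le\G$ and a $\La$-algebra $B$, put
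$$F^\La(B):=K_*(\cA(\La,N\otimes B)).$$
The functors $F^\La$ also have the properties in Lemma~\ref{functor}.

\begin{definition}
A $\La$-space $Z$ is {\sf null} if $F^\La(B)=0$ for every $\La$-$C_0(Z)$-algebra $B$. A subgroup $\La\le\G$ is {\sf null} if the one-point $\La$-space is null. A subgroup $L\le\G$ is {\sf good} if every $\La\le\G$ virtually contained in $L$, that is, with $[\La:\La\cap L]<\infty$, is null.
\end{definition}

\begin{lemma}\label{null}
\begin{itemize}
\item[(1)] A $\La$-space is null if it maps continuously and equivariantly to a null space, or is an increasing union of null invariant open sets, or has a null invariant open set with null complement.
\item[(2)] A discrete $\La$-space is null if and only if its stabilizers are null.
\item[(3)] Finite subgroups are good. A subgroup conjugate to, or virtually contained in, a good subgroup is good.
\end{itemize}
\end{lemma}

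\begin{proof}
Parts (1) and (2) follow from Lemma~\ref{functor}. By (2), $\La$ is null exactly when the $\G$-space $\G/\La$ is, so nullity is invariant under conjugation. If $\La$ is finite, then $N\otimes B$ is $KK^\La$-equivalent to $0$. This gives (3).
\end{proof}

For a countable $\La$-set $D$, let $\Prob(D)$ be the set of finitely supported probability measures on $D$, with the $\ell^1$ metric. A $\La$-space $Z$ is {\sf $D$-amenable} if there are continuous maps $\nu_n:Z\to\Prob(D)$ with
$$\lim_{n\to\infty}\ \sup_{z\in Z}|\nu_n(gz)-g\nu_n(z)|_1=0\qquad\text{for each }g\in\La.$$
The next proposition is a relative version of the theorems of Higson-Kasparov~\cite{HK} and Tu~\cite{Tu} on amenable groups and actions. It rests on the same Bott periodicity theorem.

\begin{proposition}\label{amenable}
If the stabilizers of the points of $D$ are good, then every $D$-amenable $\La$-space $Z$ is null.
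\end{proposition}

\begin{proof}
We may replace $D$ by $D\times\mathbb N$. Put $\Sigma:=C_0(\mathbb R)$. Let
$$\fB:=\varinjlim_W\ \Sigma\,\widehat\otimes\,C_0(W,\operatorname{Cliff}(W))$$
be the Higson-Kasparov-Trout algebra of the Euclidean space $\mathbb R[D]\subseteq\ell^2(D)$, where $W$ runs over the finite dimensional subspaces. We forget its grading. We need the following facts from~\cite{HKT,HK}. None of them requires the action to be proper.
\begin{itemize}
\item[(a)] Each $v\in\mathbb R[D]$ has a Bott homomorphism $\beta_v:\Sigma\to\fB$, given by the functional calculus of $x\widehat\otimes1+1\widehat\otimes(w-v)$. We have $g\circ\beta_v=\beta_{gv}$, and $v\mapsto\beta_v(f)$ is uniformly continuous for each $f$.
\item[(b)] $\fB$ is a $\La$-$C_0(\Omega)$-algebra, where $\Omega:=\{(w,s)\in\ell^2(D,\mathbb R)\times\mathbb R\mid\|w\|^2\le s\}$ has the weak topology in the variable $w$. For even $f$, the element $\beta_v(f)$ is the central function $f\big((s-2\langle w,v\rangle+\|v\|^2)^{1/2}\big)\in C_0(\Omega)$.
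\item[(c)] $\beta_0$ has a left inverse in $E^\La$.
\end{itemize}

We first show that $\Omega_0:=\{(w,s)\in\Omega\mid w\ne0\}$ is null. It is the increasing union of the invariant open sets
$$O_j:=\{(w,s)\in\Omega\mid s<j,\ \ |w(a)|>1/j\text{ for some }a\in D\}.$$
On $O_j$, the set $T(w):=\{a\mid |w(a)|>1/j\}$ has between $1$ and $j^3$ elements. The condition $\#T(w)\ge k$ is open, and $T$ is locally constant on the set where $\#T(w)=k$. So this set maps to the discrete set of $k$-element subsets of $D$. The stabilizer of such a subset virtually fixes a point of $D$, and is therefore null. By Lemma~\ref{null}, $\Omega_0$ is null. Put $\fB_0:=C_0(\Omega_0)\fB$.

Interpolate the maps $\nu_n$ linearly to real values of $n$, and put $v_n(z):=\nu_n(z)^{1/2}$. These are unit vectors, and $\sup_z\|v_n(gz)-gv_n(z)\|\to0$. Let $B$ be a $\La$-$C_0(Z)$-algebra. For $\tau\in[0,1]$, define homomorphisms
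$$\varphi_{n,\tau}:C_0(-1,1)\otimes B\to\fB\otimes B,\qquad f\otimes b\mapsto\big(z\mapsto\beta_{\tau v_n(z)}(f)\big)\cdot b,$$
using the $C_0(Z)$-structure of $B$. By (a), they form a homotopy of equivariant asymptotic morphisms as $n\to\infty$.

At $\tau=0$ we get the restriction of $\beta_0\otimes1$. It is injective on $F^\La$ by (c), since $C_0(-1,1)\subseteq\Sigma$ is a homotopy equivalence. At $\tau=1$ the values lie in $\fB_0\otimes B$. Indeed, $C_0(-1,1)$ has an approximate unit of even functions $f$, and by (b), $\beta_v(f)$ vanishes on $\{w=0\}$ when $\|v\|=1$. Since $F^\La(\fB_0\otimes B)=0$, we get $F^\La(C_0(-1,1)\otimes B)=0$. Hence $F^\La(B)=0$.
\end{proof}

To prove that $L$ is good, we must handle groups $\La$ that are only virtually contained in $L$. We use the following {\sf induction construction}. Choose $\La_0\le\La\cap L$ normal and of finite index in $\La$. For an $L$-set $Z$, write $\La\times_{\La_0}Z=\bigsqcup_iZ_i$, where $i\in\La/\La_0$ and each $Z_i$ is a copy of $Z$. Then $\La$ acts on $\bigsqcup Z_i$ and on $\prod Z_i$. If the stabilizers of $L$ on $Z$ are good, so are the stabilizers of $\La$ on both sets, by Lemma~\ref{null}(3).

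\begin{proposition}\label{lie}
Let $L\le\G$ act isometrically on $M$, which is a point or a symmetric space of non-compact type. Suppose that $M$ is $D$-amenable for an $L$-set $D$ with good stabilizers. Then $L$ is good.
\end{proposition}

\begin{proof}
Let $\La$ be virtually contained in $L$, and apply the induction construction. Averaging the maps $\nu_n$ over the factors shows that the $\La$-space $M':=\prod M_i$ is $\bigsqcup D_i$-amenable. So $M'$ is null by Proposition~\ref{amenable}. If $M$ is a point, we are done.

Otherwise, let $G$ be the isometry group of $M'$. Kasparov's element $\gamma\in KK^G(\mathbb C,\mathbb C)$ factors through $C_0(T^*M')$~\cite{K2}. Its pullback to $\La$ therefore acts as zero on $F^\La(B)$ for every $B$. On the other hand, Lafforgue~\cite[Chapter 2]{L1} shows that $\gamma=1$ in $KK^{\rm ban}_{G,\ell_j}(\mathbb C,\mathbb C)$ for a sequence of length functions $\ell_j$ decreasing to $0$; see also~\cite[Section 1.5]{L2}. These equalities pull back to $\La$. By his descent theorem~\cite[Chapter 1]{L1}, an element of $KK^\La(\mathbb C,\mathbb C)$ with this property acts as the identity on $K_*(\cA(\La,A))$ for every $\La$-algebra $A$. Hence $F^\La(B)=0$.
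\end{proof}

\section{The transfer to a Higson compactification.}

The purpose here is to pass from a group to a boundary without losing K-theory.

Let a countable group $\La$ act on a bicombed pair $(X,Y)$, and fix $o\in Y$. Put $R:=R_0+1$. The nerve of the cover of $X$ by the open balls $B(y,R)$, $y\in Y$, is uniformly locally finite, and so finite dimensional. Let $\Delta$ be its set of nonempty simplices, and put $\Delta_+:=\Delta\cup\{\emptyset\}$. After a choice of orientations, $\Delta_+$ is a basis of the augmented chain complex, with $\emptyset$ in degree $-1$. The group $\La$ acts by signed permutations commuting with the boundary $\p$. For $t>0$ define weights
$$w_t(\s):=e^{t\,d(o,\s)},\qquad w_t(\emptyset):=1,$$
where $d(o,\s)$ is the distance to the nearest vertex. The operator $\p$ is bounded on $\ell^1(\Delta_+,w_t)$. The next lemma follows Lafforgue's construction for bolic spaces~\cite{L1}.

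\begin{lemma}\label{contraction}
There is an operator $h$ of degree one with $\p h+h\p=1$ that is bounded on $\ell^1(\Delta_+,w_t)$ for every $t>0$.
\end{lemma}

\begin{proof}
Balls in $X$ are convex for the bicombing, so nonempty intersections of balls are contractible. By the nerve theorem, the restriction of our cover to a ball $B(x,r+R)$ has contractible nerve. Hence every cycle $z$ with vertices in $B(x,r)$ bounds a chain with vertices in $B(x,r+2R)$. By uniform local finiteness, this chain can be chosen of $\ell^1$ norm at most $C(r)|z|_1$. All fillings below are chosen in this way.

For each integer $j\ge0$ we define a chain map $P_j$, by induction on the dimension. Let $P_j$ fix $\emptyset$ and all simplices whose vertices are within $j$ of $o$. Send any other vertex $y$ to a point of $Y$ within $R_0$ of $c^j_o(y)$, and any other simplex $\s$ to a filling of $P_j\p\s$. For $j=0$, send all vertices to $o$ and all higher simplices to $0$.

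Next define $h_j$, again by induction on the dimension. It is zero on $\emptyset$ and on the simplices whose vertices are within $j$ of $o$. For any other $\s$, let $h_j\s$ be a filling of the cycle $P_{j+1}\s-P_j\s-h_j\p\s$. Then $\p h_j+h_j\p=P_{j+1}-P_j$.

By~(\ref{cone}), the maps $c^j_o$ are $2$-Lipschitz, and $c^j_o$ is within $1$ of $c^{j+1}_o$. The dimension is finite. So there is a constant $C$ such that $P_j\s$ and $h_j\s$ have $\ell^1$ norm at most $C$ and are supported within $C$ of $c^j_o(y)$, for any vertex $y$ of $\s$.

Let $h_{-1}$ send $\emptyset$ to $o$ and the other simplices to $0$, so that $\p h_{-1}+h_{-1}\p=P_0$. Put $h:=\sum_{j\ge-1}h_j$. Then $\p h+h\p=1$. For $\s\in\Delta$, the weighted norm of $h\s$ is at most
$$\sum_{0\le j\le d(o,\s)+2R}Ce^{t(j+C)}\le C_t\,w_t(\s).\qedhere$$
\end{proof}

A bounded function $f$ on $\Delta$ has {\sf vanishing variation} if, for each $r$, we have $f(\s)-f(\s')\to0$ as $\s\to\infty$ with $d(\s,\s')\le r$. By a {\sf Higson compactification} $\overline\Delta$ we mean the spectrum of a separable, unital, $\La$-invariant $C^*$-algebra of such functions that contains $c_0(\Delta)$.

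\begin{theorem}\label{transfer}
For every Higson compactification $\overline\Delta$, every unconditional completion $\cA(\La)$ and every $\La$-algebra $A$, the inclusion of the constant functions induces an injection
$$\iota_*:K_*(\cA(\La,A))\to K_*\big(\cA(\La,C(\overline\Delta,A))\big).$$
\end{theorem}

\begin{proof}
By suspension it suffices to treat $K_0$. By split exactness we may adjoin a unit to $A$, so we assume that $A$ is unital.

For $t\ge0$, let $\cA_t(\La)$ be the unconditional completion with norm $\big\|g\mapsto e^{t\,d(o,go)}f(g)\big\|_{\cA}$. Put
$$J_t:=\cA_t(\La,A),\qquad \bar J_t:=\cA_t(\La,C(\overline\Delta,A)).$$
On finitely supported elements these norms decrease to the original one as $t\to0$. So $J_0$ and $\bar J_0$ are the Banach algebra inductive limits of the $J_t$ and the $\bar J_t$. Let $x\in K_0(J_0)$ satisfy $\iota_*x=0$. By continuity of K-theory, for some $t>0$ it is the image of a class $x_t\in K_0(J_t)$ with $\iota_*x_t=0$ in $K_0(\bar J_t)$. Fix this $t$.

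\smallskip\noindent{\bf Step 1.} {\it A complex of Banach modules.}
For a finitely supported function $\xi:\Delta_+\times\La\to A$, put $|\xi|(g):=\sum_\s w_t(\s)\|\xi(\s,g)\|$. Let $\cE$ be the completion of the space of such functions in the norm $\big\||\xi|\big\|_{\cA}$. It is a graded right Banach $J_0$-module, densely spanned by the elements $\s\otimes a$ with $a\in J_0$. Let $\cL$ be the algebra of bounded $J_0$-linear operators on $\cE$.

A bounded operator $T$ on $\ell^1(\Delta_+,w_t)$ satisfies $|T\xi|\le\|T\|\,|\xi|$. So $\p$ and $h$ belong to $\cL$. Let $e\in\cL$ be the projection onto $\emptyset\otimes J_0$, and let $\cK$ be the closed ideal generated by $e$. It contains all finite matrices over $J_0$ indexed by $\Delta_+$. Left multiplication on $\emptyset\otimes J_0$ is an isomorphism $\varepsilon:J_0\to e\cK e$. By Morita invariance, $\varepsilon_*:K_0(J_0)\to K_0(\cK)$ is bijective. Define a closed subalgebra of $\cL$ by
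$$\cD:=\{T\in\cL\mid T\text{ has degree }0\text{ and }[T,\p]\in\cK\}.$$

For $f\in C(\overline\Delta,A)$, $g\in\La$ and $\s\in\Delta$, put
$$\pi(fu_g)(\s\otimes a):=g\s\otimes f(g\s)u_ga,\qquad \pi(fu_g)(\emptyset\otimes a):=0.$$
We have $w_t(g\s)\le e^{t\,d(o,go)}w_t(\s)$. Hence $|\pi(\sum f_gu_g)\xi|$ is dominated by the convolution of $g\mapsto e^{t\,d(o,go)}\|f_g\|$ with $|\xi|$. So $\pi$ extends to a continuous homomorphism $\bar J_t\to\cL$.

Its image lies in $\cD$. Indeed, $[\pi(u_g),\p]\in e\cL$. Modulo $e\cL$, the nonzero entries of $[\pi(f),\p]$ are $\pm(f(\s')-f(\s))$, with $\s'$ a face of $\s$ of codimension one. These entries tend to $0$ at infinity, and each column contains boundedly many. So $[\pi(f),\p]$ is, modulo $e\cL$, a norm limit of finite matrices.

\smallskip\noindent{\bf Step 2.} {\it An index map.}
Let $q\in M_n(\cD)$ be an idempotent, with even and odd parts $q_+$ and $q_-$. Put $T_q:=q(\p+h)q$. Since $\p^2=0$ and $\p h+h\p=1$,
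\begin{equation}\label{square}
T_q^2\equiv q+(qhq)^2\pmod{M_n(\cK)}.
\end{equation}
The operator $qhq$ raises the degree, so it is nilpotent. Thus the odd operator $T_q$ is an isomorphism from $q_+$ to $q_-$ modulo $\cK$. The triple $(q_+,q_-,T_q)$ defines a class in the relative group $K_0(\cL,\cK)=K_0(\cK)$. This class is additive in $q$ and constant along paths of idempotents. So we obtain a homomorphism
$$\ind:K_0(\cD)\to K_0(\cK).$$
If $q$ commutes with $\p$, then~(\ref{square}) is an equality, $T_q$ is an isomorphism, and $\ind[q]=0$. If $q\in M_n(e\cK e)$, then $q_+=0$ and $\ind[q]=-[q]$.

\smallskip\noindent{\bf Step 3.} {\it Conclusion.}
Let $p\in M_n(J_t)$ be an idempotent. The idempotents $\pi(\iota p)$ and $\varepsilon(p)$ are orthogonal. Their sum is the action of $p$ on the whole augmented complex, and it commutes with $\p$. By Step~2, $\ind[\pi(\iota p)]=\varepsilon_*[p]$. Therefore
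$$\varepsilon_*x=\ind(\pi_*\iota_*x_t)=0,$$
and so $x=0$.
\end{proof}

Call a map $m:Y\times Y\to\Prob(D)$ {\sf slowly varying} if, for each $r$,
$$\sup\big\{|m(x,y)-m(x',y')|_1\ \big|\ d(x,x')\le r,\ d(y,y')\le r,\ d(x,y)\ge n\big\}\to0\quad\text{as }n\to\infty.$$
This condition depends only on the quasiisometry class of the metric. It is a relative of Ozawa's bi-exactness~\cite[Chapter 15]{BO}.

\begin{theorem}\label{criterion}
Let $L\le\G$ act on a bicombed pair $(X,Y)$ and on a countable set $D$. Suppose that there is an equivariant slowly varying map $m:Y\times Y\to\Prob(D)$, and that the stabilizers of all points of $Y$ and $D$ are good. Then $L$ is good.
\end{theorem}

\begin{proof}
Let $\La$ be virtually contained in $L$, and apply the induction construction. Then $\La$ acts on $(\prod X_i,\prod Y_i)$, which is a bicombed pair for the sum metric and the product bicombing. For $x\ne y$ in $\prod Y_i$, consider the measure
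$$\sum_i\frac{d(x_i,y_i)}{d(x,y)}\,m_i(x_i,y_i)\in\Prob\Big(\bigsqcup D_i\Big),$$
and use equal coefficients when $x=y$. This map is equivariant. It is slowly varying, because the coefficients vary slowly and the $i$-th coefficient is small unless $d(x_i,y_i)$ is large. So $\La$ satisfies the hypotheses of the theorem. We rename its data $X,Y,D,m$ and show that $\La$ is null.

Let $(\phi_z)_{z\in Y}$ be the Lipschitz partition of unity on $X$ obtained by normalizing the functions $\max\{R-d(z,\cdot),0\}$. For $y\in Y$ put
$$\nu_n(y):=\sum_{z\in Y}\phi_z\big(c^n_o(y)\big)\,m(o,z).$$
For fixed $n$, these measures are supported in one finite subset of $D$, and $\nu_n$ has vanishing variation by~(\ref{cone}).

Let $g\in\La$. By~(\ref{cone}), the points $c^n_o(gy)$ and $gc^n_o(y)=c^n_{go}(gy)$ are within $d(o,go)$ of each other. Suppose $d(o,gy)\ge n$. Then $\nu_n(gy)$ is a convex combination of measures $m(o,z)$, and $g\nu_n(y)$ is a convex combination of measures $m(go,z')$, where always $d(o,z)\ge n-R$ and $d(z,z')\le d(o,go)+2R$. Hence
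\begin{equation}\label{corona}
\lim_{n\to\infty}\ \limsup_{y\to\infty}\ |\nu_n(gy)-g\nu_n(y)|_1=0.
\end{equation}

View $\nu_n$ as a function on $\Delta$ by choosing a vertex in each simplex. Let $\overline\Delta$ be the Higson compactification generated by the coordinates of all the $\nu_n$ and their translates. By~(\ref{corona}), the space $\overline\Delta\setminus\Delta$ is $D$-amenable, so it is null by Proposition~\ref{amenable}. The stabilizer of a simplex virtually fixes a vertex, so $\Delta$ is null. Hence $\overline\Delta$ is null. For any $\La$-algebra $B$, Theorem~\ref{transfer} with $A=N\otimes B$ embeds $F^\La(B)$ in $F^\La(C(\overline\Delta,B))=0$.
\end{proof}

\section{Definition and properties of $m(x,y)$.}

We now construct a slowly varying map on every HH graph. We average over nested sets, a device familiar from proofs of boundary amenability and property~A~\cite[Section 5.3]{BO}, \cite{SW}.

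For nonzero, nonnegative, finitely supported functions $f_k$ on a set $D$, put
$$\Av_n(f):=\frac1n\sum_{k=1}^n\frac{f_k}{|f_k|_1}\in\Prob(D).$$

\begin{lemma}\label{average}
Suppose that $f_0\le f_1\le\dots\le f_{n+r}$, and that $f_{k-r}\le f'_k\le f_{k+r}$ for $r\le k\le n$. Then
$$|\Av_n(f)-\Av_n(f')|_1\le\frac{2r}n\Big(1+2\log\frac{|f_{n+r}|_1}{|f_0|_1}\Big).$$
\end{lemma}

\begin{proof}
For $k\ge r$, the normalizations of $f_k$ and $f_k'$ both dominate $f_{k-r}/|f_{k+r}|_1$. So their distance is at most
$$2\Big(1-\frac{|f_{k-r}|_1}{|f_{k+r}|_1}\Big)\le2\log\frac{|f_{k+r}|_1}{|f_{k-r}|_1}.$$
These bounds sum to at most $4r\log(|f_{n+r}|_1/|f_0|_1)$. The terms with $k<r$ contribute at most $2r$.
\end{proof}

Let $Y$ be an HH graph. An unbounded domain is {\sf isolated} if it is orthogonal to no unbounded domain. Let $\fS^\circ$ be the set of unbounded domains that are not isolated.

\begin{proposition}\label{measures}
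There is a slowly varying map $m:Y\times Y\to\Prob(Y\sqcup\fS^\circ)$ that is equivariant under all automorphisms of $Y$.
\end{proposition}

\begin{proof}
Write $\la=\la(x,y)$. By~(\ref{poly}), $\la\to\infty$ as $d(x,y)\to\infty$. By (H1), moving $x$ and $y$ by at most $k$ changes $\la$ by $O(k+1)$. Let $\Phi(x,y)$ consist of
\begin{itemize}
\item the domains $U\in\fS^\circ$ with $d_U(x,y)\ge\la/2$, and
\item the points $p\in I_{\theta_0}(x,y)$ such that $d_W(x,p)\ge\la/4$ and $d_W(p,y)\ge\la/4$ for some isolated domain $W$.
\end{itemize}
For large $\la$ this set is nonempty. Indeed, take $W$ with $d_W(x,y)\ge3\la/4$. Then $W$ is unbounded. If it is not isolated, it lies in $\Phi(x,y)$. If it is isolated, the sequence in (H4) contains a suitable point $p$. Put
$$\Phi_k(x,y):=\bigcup\{\Phi(x',y')\mid d(x,x')\le k,\ d(y,y')\le k\}.$$

We claim that there is a constant $\theta$ such that, for large $\la$,
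\begin{equation}\label{claim}
\Phi_k(x,y)\subseteq\Rel(x,y)\cup I_\theta(x,y)\qquad\text{whenever }k\le2\sqrt\la.
\end{equation}
For the domains in $\Phi_k(x,y)$ this follows from (H1). Let $p$ be a point of $\Phi(x',y')$, with $x',y'$ as above, and let $W$ be its isolated domain. In $\cC W$, the sets $\{x,x'\}$, $\{p\}$ and $\{y,y'\}$ project to sets of diameter $O(\sqrt\la)$ that are at least $\la/5$ apart. We show that $\pi_U(p)$ is uniformly close to $[x,y]_U$ for every domain $U$.

\smallskip\noindent{\bf Case 1.} $U=W$. The point $\pi_W(p)$ is close to $[x',y']_W$ and far from $[x,x']_W$ and $[y,y']_W$. Quadrilaterals are thin, so it is close to $[x,y]_W$.

\smallskip\noindent{\bf Case 2.} $U\perp W$. Since $W$ is isolated, $\cC U$ is uniformly bounded.

\smallskip\noindent{\bf Case 3.} $U\trans W$. At most one of the three sets projects near $\rho^U_W$. By (H2), the points of the other two project near $\rho^W_U$ in $\cC U$. If $\{p\}$ is one of these two, then $\pi_U(p)\approx\pi_U(x)$ or $\pi_U(p)\approx\pi_U(y)$. Otherwise $x,x',y,y'$ all project near $\rho^W_U$. So does $p$, because $p\in I_{\theta_0}(x',y')$.

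\smallskip\noindent{\bf Case 4.} $W\pnest U$. By (H3), $\rho^W_U$ is close to $[x',p]_U$, to $[p,y']_U$ and to $[x,y]_U$. Since $p\in I_{\theta_0}(x',y')$, the first two facts give $\rho^W_U\approx\pi_U(p)$. The third then gives the assertion.

\smallskip\noindent{\bf Case 5.} $U\pnest W$. Suppose that $\rho^U_W$ is more than $\kappa$ away from both $[x,x']_W$ and $[y,y']_W$. Then (H3) gives $\pi_U(x)\approx\pi_U(x')$ and $\pi_U(y)\approx\pi_U(y')$, which suffices. Suppose next that $\rho^U_W$ is within $\kappa$ of $[x,x']_W$. By Case~1, the geodesic $[p,y]_W$ stays at distance at least $\la/5-O(1)$ from $\pi_W(x)$. So it is far from $\rho^U_W$, and (H3) gives $\pi_U(p)\approx\pi_U(y)$. The remaining possibility is symmetric.

\smallskip
This proves~(\ref{claim}). By (H7) and~(\ref{poly}), the cardinality of $\Phi_k(x,y)$ for $k\le2\sqrt\la$ is bounded by a polynomial in $\la$.

For large $\la$, let $f_k$ be the characteristic function of $\Phi_k(x,y)$, and define
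$$m(x,y):=\Av_n(f),\qquad n:=\lfloor\sqrt\la\rfloor.$$
For the remaining pairs, let $m(x,y)$ be the point mass at $x$. The map $m$ is equivariant. If $x',y'$ are within an integer distance $r$ of $x,y$, then
$$\Phi_{k-r}(x,y)\subseteq\Phi_k(x',y')\subseteq\Phi_{k+r}(x,y).$$
For large $\la$, the integers $n$ attached to the two pairs differ by at most one, and such a change moves the average by $O(1/n)$. Lemma~\ref{average} now gives $|m(x,y)-m(x',y')|_1=O(r\la^{-1/2}\log\la)$.
\end{proof}

\section{Stabilizers of domains.}

The results so far reduce the problem to the stabilizers of the domains in $\fS^\circ$. In this section we show that such a stabilizer virtually preserves a product of simpler spaces.

Let $Y$ be an HH graph with automorphism group $H$, and fix $o\in Y$. For a family $\cU$, let $H_\cU$ be the subgroup fixing each member of $\cU$. A subgroup $H'\le H$ is {\sf cobounded on} a set $\mathfrak T$ of domains if there is a constant $C$ with the following property: for each $x\in Y$, some $g\in H'$ satisfies $d_T(go,x)\le C$ for all $T\in\mathfrak T$. By (H1), this property passes to subgroups of finite index.

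\begin{lemma}\label{cobounded}
For every family $\cU$, the group $H_\cU$ is cobounded on $\cU^\perp$.
\end{lemma}

\begin{proof}
By (H6) we can choose $a\in Y$ with all $d_U(o,a)$, $U\in\cU$, so large that $\cU\subseteq\Rel(o*x,a*x)$ for every $x$. By (H6) and (H4), the distance $d(o*x,a*x)$ is bounded independently of $x$. So there are a finite set $Y_0\subseteq Y$ and elements $g_x\in H$ such that $g_x^{-1}$ moves both $o*x$ and $a*x$ into $Y_0$.

The sets $\Rel(y,y')$ with $y,y'\in Y_0$ are finite. Hence the tuple $(g_x^{-1}U)_{U\in\cU}$ takes finitely many values, and the $g_x$ lie in finitely many cosets $H_\cU g$. It follows that $o*x$ is at bounded distance from $H_\cU o$. Finally, $\pi_T(o*x)\approx\pi_T(x)$ for $T\in\cU^\perp$.
\end{proof}

Let $\cU'$ be the set of maximal elements, for nesting, among the unbounded domains in $\cU^\perp$. Every unbounded domain in $\cU^\perp$ is nested in a member of $\cU'$, and $H_\cU$ permutes $\cU'$. The next lemma adapts the theorem of Petyt and Spriano on eyries~\cite{PS}.

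\begin{lemma}\label{eyries}
The set $\cU'$ is a family.
\end{lemma}

\begin{proof}
Distinct members of $\cU'$ are not nested. Suppose that two of them, $V_0$ and $V_1$, are transverse. Apply (H2) to $gV_0\trans gV_1$ and the point $o$. The distance from $\pi_{gV_i}(go)$ to $\rho^{gV_{1-i}}_{gV_i}$ does not depend on $g$. So there is a constant $C$ such that
\begin{equation}\label{one}
\min_{i=0,1}d_{gV_i}(o,go)\le C\qquad\text{for every }g\in H_\cU.
\end{equation}

We claim that, for all $k\ge0$ and $K\ge C$, there is $g\in H_\cU$ such that $d_W(o,go)>K$ for at least $k$ domains $W\in\cU'$. This is trivial for $k=0$. Assume it for $k$, and let $K$ be given. By Lemma~\ref{cobounded}, choose $g_0,g_1\in H_\cU$ with $d_{V_i}(o,g_io)>K+C$. Put $K':=K+\kappa\max_id(o,g_io)+\kappa$. Choose $g$ and $k$ domains $W$ with $d_W(o,go)>K'$, and choose $i$ with $d_{gV_i}(o,go)\le C$ by~(\ref{one}). Then $gV_i$ is not among the $k$ domains. By the triangle inequality, $d_W(o,gg_io)>K$ for these $k$ domains and for $W=gV_i$. This proves the claim.

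Thus $\Rel(o*o,o*go)$ can be made to contain arbitrarily many members of $\cU'$. By passing up, one of them is properly nested in a domain $T$ for which $d_T(o*o,o*go)$ is as large as we wish. Such a $T$ is unbounded, and it lies in $\cU^\perp$ by (H6). This contradicts maximality.
\end{proof}

\begin{proposition}\label{product}
For every $U\in\fS^\circ$ there is a family $\cV$, with at least two members, such that
\begin{itemize}
\item[(1)] the stabilizer of $U$ in $H$ is virtually contained in $H_\cV$;
\item[(2)] every domain in $\cV^\perp$ is bounded;
\item[(3)] $H_\cV$ is cobounded on $\fS_V$ for each $V\in\cV$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\cW_1:=\{U\}'$, $\cW_2:=\cW_1'$ and $\cV:=\cW_1\cup\cW_2$. By Lemma~\ref{eyries} these are families. Since $U$ is not isolated, $\cW_1$ is nonempty. Since $U\in\cW_1^\perp$, the domain $U$ is nested in a member of $\cW_2$. Hence $\cW_2$ is nonempty, and $\cW_1\subseteq\cW_2^\perp\subseteq\{U\}^\perp$. It follows that $\cW_2'=\cW_1$.

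The stabilizer of $U$ permutes the finite set $\cV$, which gives (1). An unbounded domain in $\cW_1^\perp$ is nested in a member of $\cW_2$, which gives (2). Each of $H_{\cW_1}$ and $H_{\cW_2}$ permutes $\cV$, and so contains $H_\cV$ with finite index. By Lemma~\ref{cobounded}, $H_\cV$ is cobounded on $\cW_1^\perp$ and on $\cW_2^\perp$. This gives (3).
\end{proof}

The group $H_\cV$ only quasi-acts on the factors ${\bf F}_V$. We replace these quasi-actions by actions using the following result. A set of group elements is called {\sf bounded} if its quasi-orbits are bounded.

\begin{theorem}[{Margolis~\cite[Proposition B and Corollary G]{Ma}}]\label{margolis}
Let a group $G$ quasi-act coboundedly on a quasigeodesic space $F$.
\begin{itemize}
\item[(1)] Suppose that $G$ has a bounded subgroup $G_0$ such that every bounded subset of $G$ lies in finitely many left cosets of $G_0$. Then the quasi-action is quasi-conjugate to an action on a connected locally finite graph.
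\item[(2)] Suppose that $F$ is a proper geodesic hyperbolic space, that $\p F$ has at least three points, and that $G$ fixes none of them. Then the quasi-action is quasi-conjugate to an isometric action on a connected locally finite graph, or on a rank one symmetric space of non-compact type.
\end{itemize}
\end{theorem}

Call an unbounded domain {\sf minimal} if every domain properly nested in it is bounded.

\begin{proposition}\label{factors}
Let $G\le H$ fix an unbounded domain $V$ and be cobounded on $\fS_V$. Then at least one of the following holds.
\begin{itemize}
\item[(a)] $G$ acts by automorphisms on an HH graph $Y_V$ with set of domains $\fS_V$, and each vertex stabilizer $G_y$ satisfies $\sup_{T\nest V}\diam\pi_T(G_yo)<\infty$.
\item[(b)] $V$ is minimal, and the action of $G$ on $\cC V$ is quasi-conjugate to an isometric action on a symmetric space $M_V$ of non-compact type.
\item[(c)] $V$ is minimal, and a finite index subgroup of $G$ fixes a point $\xi_V\in\p\cC V$.
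\end{itemize}
\end{proposition}

\begin{proof}
Use the operation $*$ for the family $\{V\}$. By (H4) and (H6), the formula $g\cdot p:=(gp)*o$ defines a cobounded quasi-action of $G$ on ${\bf F}_V$.

Suppose first that it is quasi-conjugate to an action on a connected locally finite graph, through a map $q:Y_V\to{\bf F}_V$. Pull back the structure of ${\bf F}_V$ along the quasiisometry $q$, and replace the projection of $y\in Y_V$ to $\cC T$ by
$$\bigcup_{g\in G}g^{-1}\pi_{gT}(q(gy)).$$
This set is uniformly close to $\pi_T(q(y))$, and it is exactly equivariant. The action on $Y_V$ is cobounded, so $Y_V$ is an HH graph. Vertex stabilizers have bounded quasi-orbits in ${\bf F}_V$. So (a) holds in this case.

Let $V$ be minimal. By (H4), $\pi_V:{\bf F}_V\to\cC V$ is a quasiisometry. The space ${\bf F}_V$ is quasigeodesic and uniformly locally finite, so it is quasiisometric to a locally finite graph, which is hyperbolic and unbounded. If its boundary has at most two points, or has a point fixed by $G$, then (c) holds. Otherwise Theorem~\ref{margolis}(2) gives (a) or (b).

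Now let $V$ be non-minimal, and take an unbounded domain $W_0\pnest V$. By coboundedness it has a $G$-translate $W_1$ with $\rho^{W_1}_V$ very far from $\rho^{W_0}_V$. Let $G_0\le G$ be the subgroup fixing $W_0$ and $W_1$. By the last assertion of (H1), every $T\nest V$ is transverse to, or properly contains, one of $W_0$ and $W_1$. So $G_0$ is bounded, by~(\ref{fix}) and (H4).

Choose $a_i\in Y$ with $d_{W_i}(o,a_i)$ so large that $gW_i\in\Rel\big((go)*o,(ga_i)*o\big)$ for all $g\in G$. As $g$ runs over a bounded subset of $G$, these pairs of points run over a finite set. So $(gW_0,gW_1)$ takes finitely many values, and $g$ stays in finitely many left cosets of $G_0$. Theorem~\ref{margolis}(1) now gives (a).
\end{proof}

\section{The Baum-Connes conjecture for hierarchically hyperbolic groups.}

We can now carry out the induction and draw the conclusions. In the first theorem, $\G$, $\cA$ and $N$ are still fixed as in Section~3.

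\begin{theorem}\label{induction}
Let $L\le\G$ act by automorphisms on an HH graph $Y$. If the vertex stabilizers are good, then $L$ is good.
\end{theorem}

\begin{proof}
We use induction on the complexity of $Y$. By Propositions~\ref{hull} and~\ref{measures} and Theorem~\ref{criterion}, it suffices to show that the stabilizer in $L$ of each $U\in\fS^\circ$ is good. In complexity one there is no such $U$.

Let $\cV$ be the family given by Proposition~\ref{product}. It suffices to show that the preimage $L_\cV$ of $H_\cV$ in $L$ is good. Apply Proposition~\ref{factors} to $G=H_\cV$, and assign to each $V\in\cV$ one of the types (a), (b), (c) that holds for it.

Each $V\in\cV$ is orthogonal to another domain, so it is not the greatest domain. Hence the graphs $Y_V$ of type (a) have smaller complexity than $Y$. Apply the induction hypothesis to these graphs one after another, and then pass to a subgroup of finite index. We are reduced to proving that a subgroup $L_1\le L_\cV$ is good, where $L_1$ fixes a vertex of $Y_V$ for each $V$ of type (a), and fixes $\xi_V$ for each $V$ of type (c).

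Let $M$ be the product of the spaces $M_V$ of type (b); it is a point if there are none. By Proposition~\ref{lie}, it suffices to show that the $L_1$-space $M$ is $Y$-amenable.

Let $\cV_1$ be the set of members of $\cV$ of type (b) or (c). The sets $\pi_T(L_1o)$ with $T\notin\cV_1$ have uniformly bounded diameter, for the following reasons.
\begin{itemize}
\item If $T$ is nested in a domain of type (a), use Proposition~\ref{factors}(a).
\item If $T$ is properly nested in a member of $\cV_1$, or if $T\in\cV^\perp$, then $T$ is bounded.
\item Any other $T$ is transverse to, or properly contains, a member of $\cV$, and~(\ref{fix}) applies.
\end{itemize}
For a large constant $K$, consider the $L_1$-invariant set
$$P:=\{y\in Y\mid d_T(y,go)\le K\ \text{ for all }g\in L_1\text{ and all }T\notin\cV_1\}.$$
It contains all the points $a*o$ formed with the family $\cV_1$. So $P\to\prod_{V\in\cV_1}\cC V$ is coarsely onto by (H6), and it is a quasiisometric embedding by (H4). Composing with the quasi-conjugacies of type (b), we get a quasiisometry
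\begin{equation}\label{qi}
\big(q,(\pi_V)\big):P\to M\times\prod_{V\text{ of type (c)}}\cC V,
\end{equation}
where $q$ is coarsely equivariant. The sets $Q(y):=\{g^{-1}q(gy)\mid g\in L_1\}$ are uniformly close to $q(y)$, and $Q(gy)=gQ(y)$.

Choose $\kappa'$ so that, for $V$ of type (c), every point of $\cC V$ is joined to $\xi_V$ by a $(1,\kappa')$-quasigeodesic ray. Fix a large constant $r$. For $x\in Y$, let $P_n(x)$ be the set of $y\in P$ with the following property: for each $V$ of type (c), there is such a ray $\alpha$ starting in $\pi_V(x)$ with $\alpha(n)$ within $r$ of $\pi_V(y)$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,r]$, and equal to $0$ on $[r+1,\infty)$. For $z\in M$, define functions on $Y$ by
$$f^{n,z}_k(y):=\begin{cases}\chi\big(d(z,Q(y))\big)&\text{if $y\in P_n(x)$ for some $x$ with $d(o,x)\le k$,}\\0&\text{otherwise.}\end{cases}$$
They increase with $k$. Since~(\ref{qi}) is coarsely onto, for $r$ large we have $|f^{n,z}_0|_1\ge1$ for all $n$ and $z$.

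Let $n$ be large and $k\le2\sqrt n$. For $V$ of type (c), fix a ray $\alpha_V$ from $\pi_V(o)$ to $\xi_V$. The rays $\alpha$ that occur start within $O(\sqrt n)$ of $\alpha_V(0)$. By hyperbolicity, $\alpha(n)$ is uniformly close to $\alpha_V([0,2n])$. Since~(\ref{qi}) is a quasiisometry and $Y$ is uniformly locally finite,
$$|f^{n,z}_k|_1=O\big(n^{\#\cV}\big)\qquad\text{uniformly in }z.$$
For the same reason, the supports stay in a finite set when $z$ stays in a bounded set. Thus $\nu_n(z):=\Av_{\lfloor\sqrt n\rfloor}(f^{n,z})$ defines a continuous map $M\to\Prob(Y)$.

Let $g\in L_1$ and $l:=d(o,go)$. Since $gP_n(x)=P_n(gx)$, we have
$$f^{n,gz}_{k-l}\le g\cdot f^{n,z}_k\le f^{n,gz}_{k+l}\qquad\text{for }k\ge l.$$
Lemma~\ref{average} gives $\sup_z|\nu_n(gz)-g\nu_n(z)|_1=O(l\,n^{-1/2}\log n)$. So $M$ is $Y$-amenable.
\end{proof}

\begin{theorem}\label{bost}
Let $\G$ be a countable group with a finite subnormal series in which each quotient is amenable or embeds in a hierarchically hyperbolic group. Then the assembly map
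$$\mu_{\cA}:K_*^{\rm top}(\G,A)\to K_*(\cA(\G,A))$$
is bijective for every unconditional completion $\cA(\G)$ and every separable $\G$-$C^*$-algebra $A$.
\end{theorem}

\begin{proof}
By Meyer and Nest~\cite[Sections 4 and 5]{MN}, there is an exact triangle $\widetilde A\to A\to N$ in $KK^\G$ with the following properties. The algebra $N$ is weakly contractible, and $K_*^{\rm top}(\G,N)=0$. The algebra $\widetilde A$ lies in the localizing subcategory generated by the algebras induced from finite subgroups.

By Lemma~\ref{functor}, $\mu_\cA$ is a natural transformation between homological functors on $KK^\G$ that commute with countable direct sums. It is bijective for proper algebras~\cite[Section 1.7]{L1}, in particular for algebras induced from finite subgroups. Hence it is bijective for $\widetilde A$. It remains to show that $K_*(\cA(\G,N))=0$, and for this it suffices to show that $\G$ is good with respect to $\cA$ and $N$.

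Let $1=\G_0\lhd\G_1\lhd\dots\lhd\G_s=\G$ be the series. The trivial group is good. Suppose that $\G_i$ is good. If $\G_{i+1}/\G_i$ is amenable, apply Proposition~\ref{lie} with $M$ a point and $D=\G_{i+1}/\G_i$. Otherwise $\G_{i+1}$ acts on the Cayley graph of a hierarchically hyperbolic group, with all vertex stabilizers equal to $\G_i$, and Theorem~\ref{induction} applies. In both cases $\G_{i+1}$ is good.
\end{proof}

\begin{theorem}\label{bc}
Every subgroup of a hierarchically hyperbolic group satisfies the Baum-Connes conjecture. In particular, so does every subgroup of the mapping class group of an orientable surface of finite type.
\end{theorem}

\begin{proof}
Hierarchically hyperbolic groups have property RD, by~\cite[Section 7]{BHS} and~\cite{Bo}. A subgroup $\G$ inherits it for the restricted length function. For large $s$, the Sobolev space $H^s(\G)$ is then an unconditional completion, and its inclusion in $C^*_r(\G)$ is an isomorphism on K-theory. The Baum-Connes assembly map is the composition of $\mu_{H^s}$ with this isomorphism~\cite[Section 1.6]{L2}. So it is bijective by Theorem~\ref{bost}. Mapping class groups are hierarchically hyperbolic by~\cite[Section 11]{BHS}.
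\end{proof}

The same argument applies to any group as in Theorem~\ref{bost} that has property RD. For torsion free groups, surjectivity of the assembly map implies the Kadison-Kaplansky conjecture~\cite{BCH}. We therefore obtain the following.

\begin{theorem}
If $\G$ is a torsion free subgroup of a hierarchically hyperbolic group, for instance of a mapping class group, then $0$ and $1$ are the only projections in $C^*_r(\G)$.
\end{theorem}

For subgroups of hyperbolic groups this is proved in~\cite{MY}. Puschnigg~\cite{Pu} treated hyperbolic groups independently, using local cyclic homology.

\end{document}
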